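# Euler systems without big image

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be odd, and let $T$ be a $p$-adic Galois representation of positive core rank whose residual representation is absolutely irreducible and is neither trivial nor cyclotomic. We prove that the Euler systems for $T$ form a free module of rank one, and that each of them comes from the determinant of the Selmer complex. In particular, every Euler system gives the sharp integral bound on the Selmer group. Nothing else is assumed about the Galois image. The proof replaces Kolyvagin derivatives by versal tame deformations and Hartogs' principle. We deduce Kato's integral divisibility for every residually irreducible newform, Mazur's main conjecture at every good ordinary non-Eisenstein prime $p\ge5$, and rank zero cases of the Bloch–Kato conjecture for Rankin–Selberg convolutions with trivial character.

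## 1. Introduction

Throughout, $p$ is an odd prime and $K$ is a number field.

### 1.1. What was known

The general theorems that bound Selmer groups by Euler systems (Kato, Perrin-Riou, Rubin, Mazur–Rubin; see [Ru, MR1]) assume the following hypothesis, or its rational analogue:

> **(τ)** Some $\tau\in G_{K(\mu_{p^\infty})}$ has $T/(\tau-1)T$ free of rank one.

Under (τ) and further hypotheses, Mazur and Rubin [MR2] proved that in every positive core rank the Stark systems form a free module of rank one and control the Selmer group. They asked how Euler systems fit into this theory, and whether it extends to general coefficient rings.

Burns and Sano [BS] then constructed "basic" Euler systems from determinants of cohomology. Burns, Sakamoto and Sano [BSS] constructed the Kolyvagin derivative in higher rank. The strongest general result I know is that of Bullach and Burns [BB], which compares Euler systems with determinants of Selmer complexes over Gorenstein rings. The Selmer bounds in these papers all use a form of (τ). The question whether all Euler systems are basic is studied in [Da], assuming the weak Leopoldt conjecture and the vanishing of $\mu$-invariants, and for the multiplicative group in [Sa, BBDS].

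Hypothesis (τ) fails in basic examples.

* It fails for an elliptic curve whose mod $p$ image has order prime to $p$. For this reason Burungale, Castella and Skinner [BCS, Theorem 1.1.2] obtain Mazur's main conjecture for such curves only up to powers of $p$.
* It fails at every $p$ for the tensor product of two newforms whose characters have trivial product. Here $G_{\mathbb Q(\mu_{p^\infty})}$ acts through $\mathrm{SO}_4$, in which all fixed spaces have even dimension.
* Studnia [St] found further Rankin–Selberg counterexamples, and asked whether their Selmer groups are still finite when the $L$-value is nonzero.

The recent preprint [Θ] adapts Rubin's argument to prove a finiteness statement for some particular representations for which (τ) can fail. Here we remove (τ) in general.

### 1.2. The main theorem

A *coefficient ring* is a complete noetherian local ring $R$ with finite residue field $\mathbb F$ of characteristic $p$. Let $S$ be a finite set of primes of $K$ containing those above $p$. Let $G_S$ be the Galois group of the maximal extension unramified outside $S\cup\infty$. We write $G_v$, $I_v$, $\mathrm{Fr}_v$ for a decomposition group, its inertia group, and arithmetic Frobenius.

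Let $T$ be a finite free $R$-module with a continuous action of $G_S$. Put $\bar T=T\otimes\mathbb F$ and $T^*=T^\vee(1)$, where $\vee$ is the linear dual. The exterior bidual of a module $M$ is $\bigcap^rM=(\bigwedge^rM^\vee)^\vee$.

For the main theorem we fix the following data.

* $R$ is reduced and $p$-torsion-free.
* For each $v\mid p$, a $G_v$-stable $R$-direct summand $T_v^+\subset T$. The classical case is $T_v^+=T$.
* For $v\in S$ with $v\nmid p$, we assume that $T^{I_v}$ is an $R$-direct summand of $T$. This is automatic if $R$ is a discrete valuation ring.
* An abelian pro-$p$ extension $\mathcal K/K$ with group $\mathcal G$, unramified at the primes $v\nmid p$ of $S$. It contains the cyclotomic $\mathbb Z_p$-extension, whose group we call $\Gamma$, and the $p$-part of the ray class field modulo each prime $\mathfrak q\notin S$.

The *core rank* is
$$r=\sum_{v\mid p}[K_v:\mathbb Q_p]\operatorname{rk}T_v^+-\sum_{v\mid\infty}\operatorname{rk}T^{G_v}.$$

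For squarefree $\mathfrak n$ prime to $S$, let $\mathcal G_{\mathfrak n}$ be the largest quotient of $\mathcal G$ unramified outside $p\mathfrak n$. Put $\Lambda_{\mathfrak n}=R[[\mathcal G_{\mathfrak n}]]$ and $T_{\mathfrak n}=T\otimes\Lambda_{\mathfrak n}$, with $\sigma\in G_K$ acting on $\Lambda_{\mathfrak n}$ by $\sigma^{-1}$. Let
$$H_{\mathfrak n}=\ker\Big(H^1(G_{S\cup\mathfrak n},T_{\mathfrak n})\to\bigoplus_{v\mid p}H^1\big(K_v,(T/T_v^+)\otimes\Lambda_{\mathfrak n}\big)\Big).$$

An *Euler system* is a family $c_{\mathfrak n}\in\bigcap^r_{\Lambda_{\mathfrak n}}H_{\mathfrak n}$ such that corestriction sends $c_{\mathfrak{nq}}$ to
$$\det\big(1-\mathrm{Fr}_{\mathfrak q}\mid T_{\mathfrak n}(-1)\big)\,c_{\mathfrak n}.$$
This is the usual definition, rewritten using Shapiro's lemma. Euler systems form an $R[[\mathcal G]]$-module $\mathrm{ES}(T)$.

Let $C_{\mathfrak n}$ be the Selmer complex of $T_{\mathfrak n}$, with the conditions $T_v^+$ above $p$, unramified conditions at the other primes of $S$, and no condition at $\mathfrak n$. Then $H^1(C_{\mathfrak n})=H_{\mathfrak n}$, and $H^2(C_{\mathfrak n})$ is the Selmer module that appears in the main conjecture. The determinant of $C_{\mathfrak n}$ maps onto a cyclic submodule $Z(C_{\mathfrak n})\subset\bigcap^rH_{\mathfrak n}$; see §2 and §5.1.

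**Theorem A.** *Suppose that $r\ge1$, and that $\bar T$ is absolutely irreducible and not isomorphic to $\mathbb F$ or $\mathbb F(1)$. Then $\mathrm{ES}(T)$ is free of rank one over $R[[\mathcal G]]$. It has a basis $z$ such that $z_{\mathfrak n}$ generates $Z(C_{\mathfrak n})$ for every $\mathfrak n$. In particular, for every Euler system $c$ and every $\mathfrak n$,*
$$c_{\mathfrak n}\in Z(C_{\mathfrak n}).$$

**Corollary.** *Suppose also that $R$ is a discrete valuation ring. Put $\Lambda=R[[\Gamma]]$ and $C=C_1\otimes^{\mathbf L}\Lambda$. If an Euler system $c$ has nonzero image $c_\Lambda\in\bigcap^rH^1(C)$, then $H^2(C)$ is torsion and*
$$\operatorname{char}H^2(C)\ \text{ divides }\ \operatorname{char}\big(\textstyle\bigcap^rH^1(C)/\Lambda c_\Lambda\big).$$
*Equality holds if and only if $c$ is a basis of $\mathrm{ES}(T)$.*

Irreducibility cannot simply be dropped. Suppose $T=T'\oplus T''$, where $T''$ has core rank zero. Multiplying an Euler system for $T'$ by lifts to $R[[\mathcal G]]$ of the Euler factors of $T''$ gives an Euler system for $T$. Its bottom class does not depend on $T''$.

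Theorem A is deduced from a local statement, Theorem B, which is valid over every coefficient ring. Theorem C is a vanishing theorem in characteristic zero, with arbitrary local conditions and no residual hypothesis. Both are stated in §3.

### 1.3. Applications

**Theorem D.** (a) *Let $f$ be a newform of weight at least $2$ and any level. Let $T$ be a stable lattice in its Galois representation at a prime above $p$, and suppose $\bar T$ is irreducible. Let $\mathbf H^i(T)$ be Kato's Iwasawa cohomology and $Z(f,T)$ his module of zeta elements [Ka, §12]. Then $Z(f,T)\subset\mathbf H^1(T)$, and $\operatorname{char}\mathbf H^2(T)$ divides $\operatorname{char}\big(\mathbf H^1(T)/Z(f,T)\big)$.*

(b) *Let $\mathcal E/\mathbb Q$ be an elliptic curve, and let $p\ge5$ be a good ordinary prime with $\mathcal E[p]$ irreducible. Let $X(\mathcal E)$ be the Pontryagin dual of its Selmer group over the cyclotomic $\mathbb Z_p$-extension. Then Mazur's main conjecture holds: $\operatorname{char}X(\mathcal E)=(L_p(\mathcal E))$ in $\mathbb Z_p[[\Gamma]]$.*

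Kato [Ka, Theorem 12.5(4)] proves (a) when the image contains $\mathrm{SL}_2(\mathbb Z_p)$, away from a possible exceptional prime ideal. Part (b) was known under (τ) [BCS].

Now let $f_1,f_2$ be cuspidal newforms of weights $k_1>k_2\ge1$, with levels $N_i$, characters $\varepsilon_i$, and representations $\rho_i$ of determinant $\varepsilon_i\chi_{\rm cyc}^{k_i-1}$. Assume the running hypotheses of [KLZ, §11.1]. In particular $p\ge5$, $p\nmid N_1N_2$, and both forms are ordinary, non-Eisenstein and $p$-distinguished. We do not assume their big image hypothesis Hyp(BI). Let $L(f_1,f_2,s)$ be the Rankin–Selberg series of [KLZ].

**Theorem E.** *Suppose $f_1$ is not CM. Let $k_2\le n\le k_1-1$, and assume $2n\ne k_1+k_2$ if $\varepsilon_1\varepsilon_2=1$. Put $V=(\rho_1\otimes\rho_2)(1-n)$. If $L(f_1,f_2,n)\ne0$, then*
$$H^1_f(\mathbb Q,V)=H^1_f(\mathbb Q,V^*)=0.$$

The $L$-value is automatically nonzero when $2n>k_1+k_2$. The theorem applies, for example, to pairs of level one forms, for which Hyp(BI) never holds. The case $(k_1,k_2)=(2,1)$ answers Studnia's question.

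### 1.4. The method

Represent the Selmer complex by an $m\times(m+r)$ matrix. Twisting by tame characters deforms this matrix, and the Euler system supplies an element of the kernel of the deformed matrix (of its $r$-th exterior bidual, if $r>1$). We use auxiliary primes at which Frobenius has *no* fixed vector.

The first-order deformation at such a prime is determined by its Frobenius in a Heisenberg extension. A commutator calculation shows that these deformations span all matrices. So the deformed matrix is generic, and its rank drops only in codimension $r+1\ge2$. Hartogs' principle then makes the Euler system class a multiple of the vector of maximal minors.

Several ingredients come from elsewhere. The first-order deformation is a tame height pairing in the sense of Mazur–Tate [MT], viewed as a Bockstein map as in [Ne]. The commutator calculation is modelled on Kummer theory for semiabelian varieties [JR]. The limit in characteristic zero is Taylor–Wiles patching [TW], which Sweeting [Sw] has applied to Euler systems. The system $z$ is that of [BS], with local conditions added. The invertibility of Euler factors in $\Lambda_{(p)}$ is also exploited, for families of quadratic twists, in [BT].

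## 2. Two-term complexes

Let $B$ be a noetherian local ring and $r\ge1$. A *two-term complex of rank $r$* is an object $C$ of the derived category represented by a map $A:P=B^{m+r}\to B^m$ in degrees $1$ and $2$. Let $A_1,\dots,A_m\in P^\vee$ be the rows of $A$, and let $\lrcorner$ denote contraction. Define
$$\textstyle\bigcap^rC=\{c\in\bigwedge^rP: A_i\lrcorner\, c=0\text{ for all }i\},$$
$$z(A)=A_1\lrcorner\cdots A_m\lrcorner\,(e_1\wedge\dots\wedge e_{m+r}),\qquad Z(C)=B\,z(A)\subset\textstyle\bigcap^rC.$$

The module $\bigcap^rC$ is the module of alternating $r$-forms on $N=\operatorname{coker}(A^\vee)$, so it is functorial in $C$. If $B$ is reduced, duals of finite modules are reflexive, and multilinear forms on $N$ extend uniquely to $N^{\vee\vee}=H^1(C)^\vee$. In that case $\bigcap^rC=\bigcap^rH^1(C)$.

Every representative of $C$ is the sum of a minimal one, unique up to isomorphism, and copies of $B\xrightarrow{1}B$. Hence $Z(C)$ is independent of the representative. The coordinates of $z(A)$ are the signed maximal minors of $A$, which generate $\operatorname{Fitt}H^2(C)$.

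Tensor products of complexes are derived. A ring map $B\to B'$ induces a map $\bigcap^rC\to\bigcap^r(C\otimes B')$, which sends a generator of $Z(C)$ to a generator of $Z(C\otimes B')$.

**Lemma 2.1.** *Let $C\xrightarrow{\iota}C'\to[B^n\xrightarrow{u}B^n]$ be an exact triangle, with the last complex in degrees $1,2$. Then $Z(C')=\det(u)\,\iota Z(C)$.*

*Proof.* The complex $C'$ is represented by $A'=\begin{pmatrix}A&*\\0&u\end{pmatrix}$, with $\iota$ the inclusion. Contracting with the last $n$ rows first gives $z(A')=\pm\det(u)z(A)$. ∎

Let $\mathfrak m$ be the maximal ideal of $B$ and $\kappa$ its residue field. Let $\mathcal C$ be a two-term complex over $D=B[t_1,\dots,t_s]/(t)^N$, with $N\ge2$. Modulo $\mathfrak m$ and $(t)^2$, write its matrix as $A^{(0)}+\sum t_iA^{(i)}$. The $A^{(i)}$ induce maps
$$\beta_i:\ker A^{(0)}\to\operatorname{coker}A^{(0)}.$$
We call $\mathcal C$ *versal* if the $\beta_i$ span the space of all $\kappa$-linear maps. This does not depend on the representative, and it can be tested over an extension of $\kappa$.

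For a ring $\Bbbk$, let $M_\Bbbk$ be the free $\Bbbk$-module on $\epsilon_0,\dots,\epsilon_s$, with $t_i\epsilon_l=\delta_{il}\epsilon_0$ and $t_i\epsilon_0=0$. For $a_1,\dots,a_s\in\ker A^{(0)}$, the definitions give
$$\sum\beta_i(a_i)=0\iff y\epsilon_0+\sum a_i\epsilon_i\in H^1(\mathcal C\otimes M_\kappa)\ \text{ for some }y.\tag{2.1}$$

**Lemma 2.2.** *Suppose $\mathfrak m^j=0$ and $\mathcal C$ is versal. Put $m=\dim H^2(\mathcal C\otimes\kappa)$, and suppose $N\ge2j+m$.*

(a) *Setting $t=0$ maps $\bigcap^r\mathcal C$ into $Z(\mathcal C\otimes_DB)$.*

(b) *If $f\in D$ kills $Z(\mathcal C)$, then $f(0)=0$.*

*Proof.* Take a minimal representative $A$, of size $m\times(m+r)$, and lift it to $B[[t]]$. The case $m=0$ is trivial. Otherwise, versality says that the entries of $A$ are linearly independent in $(\mathfrak m,t)/(\mathfrak m,(t)^2)$. Complete them to elements $x_1,\dots,x_s$ giving a basis of this space.

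The map $B[[x]]\to B[[t]]$ is an isomorphism modulo $\mathfrak m$, hence an isomorphism by flatness. The entries of $A$ are now distinct variables. Moreover $(t)^N\subset(x)^{N-j+1}$, and setting $t=0$ kills $(x)^j$.

Over $B[x]$, the maximal minors of the generic matrix $A$ generate an ideal of grade $r+1\ge2$ [BV, Theorem 2.5]. Let $U$ be the complement of their zero locus. Then $\Gamma(U,\mathcal O_U)=B[x]$. On $U$ the map $A$ is surjective, so $z(A)$ is a basis of the sheaf of solutions of the equations $A_i\lrcorner\,c=0$. Hence $z(A)$ is a basis of the module of solutions over $B[x]$.

For (a), lift $c\in\bigcap^r\mathcal C$ to $B[[x]]$. Then $A_i\lrcorner\,c\in(x)^{N-j+1}$. So each homogeneous component of $c$ of degree less than $j$ is an exact solution, and is therefore a multiple of $z(A)$. The remaining terms vanish at $t=0$.

For (b), lift $f$. Each of its homogeneous components of degree less than $j$ kills $z(A)$, and is therefore zero. ∎

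## 3. Tame deformations

In §§3–4, $R$ is any coefficient ring, and $S$ is large enough that $\operatorname{Pic}(\mathcal O_{K,S})=0$. Fix a generator of $\mathbb Z_p(1)$. For $1\le k\le\infty$ put
$$\Omega_k=K\big(\mu_{p^k},(\mathcal O_{K,S}^\times)^{1/p^k}\big).$$
This field is unramified outside $S\cup\infty$. Each auxiliary prime comes with a chosen decomposition group.

**Lemma 3.1.** *Let $k$ be finite.*

(a) *If $\mathfrak q\notin S$ splits completely in $\Omega_k$, there is a character $\chi_{\mathfrak q}:G_K\to\mathbb Z/p^k$, unramified outside $\mathfrak q$ and trivial on $G_v$ for all $v\in S$, such that*
$$\operatorname{inv}_{\mathfrak q}(\chi_{\mathfrak q}\cup\theta)=\theta(\mathrm{Fr}_{\mathfrak q})$$
*for every unramified $\theta:G_{\mathfrak q}\to\mu_{p^k}=\mathbb Z/p^k$.*

(b) *There are a prime $\mathfrak q\notin S$ and a character $\chi:G_K\to\mathbb Z/p^k$, unramified outside $\mathfrak q$ and surjective on $I_{\mathfrak q}$, such that $\chi(\mathrm{Fr}_v)$ is the generator $1$ for all $v\mid p$.*

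*Proof.* By class field theory, the $\mathbb Z/p^k$-valued characters unramified outside $\mathfrak q$ are the characters of
$$\big(\mathbb Z^S\times(\mathcal O_K/\mathfrak q)^\times\big)/\mathcal O_{K,S}^\times.$$
If $\mathfrak q$ splits in $K(\mu_{p^k})$, the power residue symbol $\ell_{\mathfrak q}:(\mathcal O_K/\mathfrak q)^\times\to\mathbb Z/p^k$ is surjective. On $S$-units it is the Kummer character of $\mathrm{Fr}_{\mathfrak q}$.

In (a), $\ell_{\mathfrak q}$ kills the $S$-units. It therefore defines a character that is trivial at $S$ and totally ramified at $\mathfrak q$. A unit multiple of this character has the stated normalization.

For (b), note that $H^1(K(\mu_{p^\infty})/K,\mu_{p^\infty})=0$, since the group is procyclic and a generator minus $1$ acts surjectively. Also $\mathcal O_{K,S}^\times$ is a direct summand of $K^\times$. So $\mathcal O_{K,S}^\times\otimes\mathbb Q_p/\mathbb Z_p$ injects into $H^1(K(\mu_{p^\infty}),\mu_{p^\infty})$. Dually, the Kummer map
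$$G_{K(\mu_{p^\infty})}\to\operatorname{Hom}(\mathcal O_{K,S}^\times,\mathbb Z_p(1))$$
is surjective. By Chebotarev's theorem we can choose $\mathfrak q$ with $\ell_{\mathfrak q}=-\sum_{v\mid p}\operatorname{ord}_v$ on $S$-units. Take $\chi=\sum_{v\mid p}\operatorname{ord}_v+\ell_{\mathfrak q}$. ∎

For each $v\in S$ fix a *local condition*: a bounded complex $U_v$ of finite free $R$-modules, with a map to the continuous cochain complex $C^\bullet(G_v,T)$. The Selmer complex is
$$C=\operatorname{Cone}\Big(C^\bullet(G_S,T)\oplus\bigoplus_{v\in S}U_v\to\bigoplus_{v\in S}C^\bullet(G_v,T)\Big)[-1].$$

We use the following standard facts ([Ne]; [FK, Proposition 1.6.5]). These cochain complexes are perfect, and they commute with derived tensor product by finite modules and algebras. Adding a prime to $S$, with the unramified condition, does not change $C$.

A *tame level* $Q=(k;\mathfrak q_1,\dots,\mathfrak q_s)$ consists of a finite $k$ and distinct primes outside $S$ that split completely in $\Omega_k$. Write $\chi_i=\chi_{\mathfrak q_i}$. Put
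$$R_Q=R[t_1,\dots,t_s]/\big((1+t_i)^{p^k}-1\big)_i,$$
with $\sigma\in G_K$ acting by $\prod(1+t_i)^{\chi_i(\sigma)}$.

Let $C_Q$ be the Selmer complex of $T\otimes R_Q$, with no condition at the $\mathfrak q_i$ and the condition $U_v\otimes R_Q$ at $v\in S$. This makes sense because $G_v$ acts trivially on $R_Q$. Setting $t=0$, the localization sequence gives a triangle
$$C\xrightarrow{\ \iota\ }C_Q\otimes_{R_Q}R\to\big[T(-1)^s\xrightarrow{u_Q}T(-1)^s\big],\qquad u_Q=\bigoplus_i(1-\mathrm{Fr}_{\mathfrak q_i}),\tag{3.1}$$
with the last term in degrees $1,2$.

If $C$ is two-term of rank $r$, then so is $C_Q$, by (3.1) and Nakayama's lemma. We then call $c\in\bigcap^rC$ *liftable* if, for every tame level $Q$, the element $\det(u_Q)\,\iota(c)$ lies in the image of $\bigcap^rC_Q$. Liftability is preserved by finite base change and by enlarging $S$.

A *point* of $R$ is a map $x:R\to E$ of one of two kinds. Either $x$ is reduction to $E=\mathbb F$, or $x$ is a finite local homomorphism to the ring of integers $\mathcal O_E$ of a nonarchimedean local field $E$. Put $V=T\otimes_xE$ and $\mathfrak p=\ker x$.

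**Theorem B.** *Suppose $C$ is two-term of rank $r\ge1$. Let $x$ be a point satisfying the following conditions.*

* **(B1)** *$V$ is absolutely irreducible and $V\not\cong V^*$.*
* **(B2)** *For $v\in S$, the complex $U_v\otimes E$ has cohomology only in degrees $0,1$. Its map to $R\Gamma(K_v,V)$ is bijective on $H^0$ and injective on $H^1$.*
* **(B3)** *If $\operatorname{char}E=0$, some $g\in G_{\Omega_\infty}$ has $V^g=0$. If $\operatorname{char}E=p$, then for each finite $k$ some $g\in G_{\Omega_k}$ acts on $V$ as a scalar different from $1$.*

*Then every liftable $c$ lies in $Z(C)_{\mathfrak p}$ after localization at $\mathfrak p$.*

For subspaces $\mathcal L_v\subset H^1(K_v,V)$, $v\in S$, let $\mathrm{Sel}\subset H^1(G_S,V)$ be the Selmer group they define. Let $\mathrm{Sel}^*\subset H^1(G_S,V^*)$ be the one defined by their orthogonal complements.

**Theorem C.** *Let $R=\mathcal O_E$, with $E/\mathbb Q_p$ finite, and let the $\mathcal L_v$ be arbitrary. Suppose that $V$ is absolutely irreducible, satisfies (B3), and has no nonzero symmetric equivariant pairing $V\times V\to E(1)$.*

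*Let $c\in H^1(G_S,T)$ map to a nonzero element of $\mathrm{Sel}$. Suppose that for every tame level $Q$ with one prime, $\det(u_Q)\,c$ lifts to a class in $H^1(G_{S\cup Q},T\otimes R_Q)$ whose localization at each $v\in S$ maps into $\mathcal L_v\otimes R_Q$. Then $\mathrm{Sel}^*=0$.*

## 4. Proofs of Theorems B and C

In §§4.1–4.2, $V$ is absolutely irreducible and satisfies (B3), and the $\mathcal L_v$ are arbitrary.

### 4.1. Bilinear forms attached to Galois elements

Put $\Omega=\Omega_\infty$ if $\operatorname{char}E=0$. If $\operatorname{char}E=p$, let $\Omega=\Omega_k$ for any finite $k$. Let $H\subset G_S$ be the subgroup acting trivially on $\Omega$ and $V$. Let $\mathcal U$ be the set of $g\in G_S$ that fix $\Omega$ and have $V^g=0$.

The set $\mathcal U$ is nonempty and $\mathcal UH=\mathcal U$. Its elements act trivially on $E(1)$, so they have no fixed vector on $V^*$ either.

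**Lemma 4.1.** *Restriction to $H$ is injective on $H^1(G_S,V)$ and on $H^1(G_S,V^*)$.*

*Proof* (compare [Ru, Appendix C]). We show that $H^1(G_S/H,V)=0$; the proof for $V^*$ is the same.

If $\operatorname{char}E=p$ or $\dim V=1$, then (B3) gives a central element of $G_S/H$ acting as a scalar different from $1$. Sah's lemma then applies.

Otherwise let $G=\operatorname{Gal}(K(V,\mu_{p^\infty})/K)$. The kernel of $G_S/H\to G$ is abelian, and $G$ acts on it by the cyclotomic character. Since $V$ is irreducible of dimension at least $2$, this kernel has no nonzero equivariant map to $V$. So it suffices to show that $H^1(G,V)=0$.

The Lie algebra $\mathfrak g$ of $G$ acts faithfully and semisimply on $V\oplus E(1)$, so it is reductive. By Lazard [La, V.2.4.10], $H^1(G,V)=H^1(\mathfrak g,V)^G$. If $V^{\mathfrak g}=0$, this vanishes by [HS, Theorem 10]. Otherwise $V^{\mathfrak g}=V$. Then $\mathfrak g=\mathbb Q_p$ with trivial $G$-action, and $H^1(\mathfrak g,V)^G=V^G=0$. ∎

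Choose cocycles representing the elements $a\in\mathrm{Sel}$ and $b\in\mathrm{Sel}^*$, linearly in $a$ and $b$. The class $a\cup b\in H^2(G_S,E(1))$ has zero local invariants. It is therefore zero, because $\operatorname{Pic}(\mathcal O_{K,S})=0$. Choose continuous cochains $\phi_{a,b}:G_S\to E(1)$, bilinearly in $(a,b)$, with $d\phi_{a,b}=a\cup b$. Explicitly,
$$\phi_{a,b}(\sigma\tau)=\phi_{a,b}(\sigma)+\sigma\phi_{a,b}(\tau)-\langle a(\sigma),\sigma b(\tau)\rangle.\tag{4.1}$$

For $g\in\mathcal U$ define a bilinear form on $\mathrm{Sel}\times\mathrm{Sel}^*$ by
$$h_g(a,b)=\phi_{a,b}(g)-\big\langle(g-1)^{-1}a(g),\,b(g)\big\rangle.$$
It depends continuously on $g$.

Let $\sigma,\tau\in H$. The elements $g\sigma\tau$ and $g\tau\sigma$ act identically on $V$, and each of $a$, $b$ takes the same value on them. Thus (4.1) gives
$$h_{g\sigma\tau}(a,b)-h_{g\tau\sigma}(a,b)=\langle a(\tau),b(\sigma)\rangle-\langle a(\sigma),b(\tau)\rangle.\tag{4.2}$$

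**Proposition 4.2.** *If $V\not\cong V^*$, the forms $h_g$, $g\in\mathcal U$, span the space of all bilinear forms on $\mathrm{Sel}\times\mathrm{Sel}^*$.*

*Proof.* Choose bases $a_1,\dots,a_n$ of $\mathrm{Sel}$ and $b_1,\dots,b_m$ of $\mathrm{Sel}^*$. Together they define an equivariant homomorphism
$$\Phi:H\to V^n\oplus(V^*)^m.$$
The $E$-span of $\Phi(H)$ is a subrepresentation. If it were proper, a nonzero equivariant map to $V$ or $V^*$ would kill it. By Schur's lemma and $V\not\cong V^*$, a nontrivial combination of the $a_i$, or of the $b_l$, would then vanish on $H$. This contradicts Lemma 4.1, so $\Phi(H)$ spans.

The matrix of the right side of (4.2) is the value at $(\Phi(\sigma),\Phi(\tau))$ of the $E$-bilinear map
$$\big((v,w),(v',w')\big)\mapsto\big(\langle v'_i,w_l\rangle-\langle v_i,w'_l\rangle\big)_{i,l}.$$
So the span of the $h_g$ contains every value of this map. These values include all matrix units. ∎

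### 4.2. Reciprocity

Let $Q$ be a tame level. Put $\Bbbk=E$ in characteristic $p$. In characteristic $0$, put $\Bbbk=\mathcal O_E/p^n$ with $n\le k$. Then $M_\Bbbk$ is an $R_Q$-module. Let $W=T\otimes\Bbbk$.

A cochain $y\epsilon_0+\sum a_i\epsilon_i$ of $G_{S\cup Q}$ with values in $T\otimes M_\Bbbk$ is a cocycle exactly when
$$da_i=0,\qquad dy=-\sum\chi_i\cup a_i.$$
For $v\in S$, the restriction of $y$ to $G_v$ is then a cocycle. Its class $y_v$ depends only on the class of $y\epsilon_0+\sum a_i\epsilon_i$.

**Lemma 4.3.** *Take such a cocycle, and suppose the $a_i$ are inflated from $G_S$. Let $b\in Z^1(G_S,W^*)$, and let $\phi_i$ be cochains of $G_S$ with $d\phi_i=a_i\cup b$. Suppose that on each $G_{\mathfrak q_l}$ the cocycle $b$ is a coboundary and $a_i=d\alpha_{il}$, with $\alpha_{il}\in W$. Then*
$$\sum_l\Big(\phi_l(\mathrm{Fr}_{\mathfrak q_l})-\big\langle\alpha_{ll},b(\mathrm{Fr}_{\mathfrak q_l})\big\rangle\Big)=\sum_{v\in S}\operatorname{inv}_v(y_v\cup b).$$

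*Proof.* By the Leibniz rule,
$$\omega=y\cup b-\sum_i\chi_i\cup\phi_i$$
is a $2$-cocycle of $G_{S\cup Q}$ with values in $\Bbbk(1)$. Its local invariants sum to zero. At $v\in S$ it equals $y\cup b$.

On $G_{\mathfrak q_l}$, put $y'=y-\sum_i\chi_i\cup\alpha_{il}$ and $\theta_i=\phi_i-\alpha_{il}\cup b$. These are cocycles, the $\theta_i$ are unramified, and
$$\omega=y'\cup b-\sum_i\chi_i\cup\theta_i.$$
The first term is a coboundary because $b$ is. For $i\ne l$, the class $\chi_i\cup\theta_i$ vanishes because both factors are unramified. By Lemma 3.1(a), the invariant of $\omega$ at $\mathfrak q_l$ is $-\theta_l(\mathrm{Fr}_{\mathfrak q_l})$. ∎

In characteristic zero we need a limiting form of this lemma. Put $L=T\otimes\mathcal O_E$, and let $g_1,\dots,g_s\in\mathcal U$. By Chebotarev's theorem there is a sequence of tame levels $Q_k$, with $k\to\infty$, whose Frobenius elements converge in $G_S$ to $g_1,\dots,g_s$. Fix such a sequence.

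**Lemma 4.4.** *Let $a_1,\dots,a_s\in H^1(G_S,L)$ map into $\mathrm{Sel}$, and let $e\ge0$. Suppose that for each $n$ and all large $k$, the tuple $(a_i\bmod p^n)$ lifts to a class in $H^1(G_{S\cup Q_k},T\otimes M_{\mathcal O_E/p^n})$ with the following property: for every $v\in S$, the class $p^ey_v$ lifts to an element of $H^1(K_v,L)$ mapping into $\mathcal L_v$. Then*
$$\sum_ih_{g_i}(a_i,b)=0\qquad\text{for all }b\in\mathrm{Sel}^*.$$

*Proof.* We may multiply the tuple $(a_i)$, and $b$, by powers of $p$. So we may assume that:

* the chosen cochains $a_i$, $b$ and $\phi_{a_i,b}$ are integral;
* the cocycles $a_i$ represent the given integral classes;
* $a_i(g_l)\in(g_l-1)L$ and $b(g_l)\in(g_l-1)L^*$ for all $i,l$.

Fix $n$. For large $k$, the Galois actions and all these cochains take the same values modulo $p^n$ at $\mathrm{Fr}_{\mathfrak q_l}$ and at $g_l$. An unramified local cocycle is determined by its value at Frobenius. So on $G_{\mathfrak q_l}$, modulo $p^n$, the cocycle $b$ is a coboundary and $a_i=d\alpha_{il}$ with $\alpha_{il}=(g_l-1)^{-1}a_i(g_l)$.

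Represent the lifted class by a cocycle whose $\epsilon_i$-components are exactly $a_i\bmod p^n$. Lemma 4.3 gives
$$p^e\sum_ih_{g_i}(a_i,b)\equiv0\pmod{p^n}.$$
Now let $n\to\infty$. ∎

### 4.3. Proof of Theorem C

Let $g\in\mathcal U$, and take $s=1$ and $g_1=g$. Push the given lifts forward along the map $R_{Q_k}\to M_{\mathcal O_E/p^n}$ sending $1$ to $\epsilon_1$. Since $\det u_{Q_k}$ tends to $\det(1-g\mid V)\ne0$, Lemma 4.4 applies to $a_1=\det(1-g\mid V)\,c$, with $e=0$. Hence $h_g(c,b)=0$ for all $g\in\mathcal U$ and $b\in\mathrm{Sel}^*$.

Suppose $b\ne0$, and let $Y\subset V\oplus V^*$ be the span of $(c,b)(H)$. By Lemma 4.1, $Y$ surjects onto both factors. By (4.2), it is isotropic for the form $\langle v',w\rangle-\langle v,w'\rangle$, so it is a proper subrepresentation. Thus $Y$ is the graph of an isomorphism $V\to V^*$. Isotropy says that the corresponding pairing is symmetric, contrary to hypothesis. ∎

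### 4.4. Proof of Theorem B

Let $\mathcal L_v$ be the image of $H^1(U_v\otimes E)$. By (B2), $H^1(C\otimes E)=\mathrm{Sel}$, and there is an exact sequence
$$H^1(G_S,V)\to\bigoplus_{v\in S}\frac{H^1(K_v,V)}{\mathcal L_v}\to H^2(C\otimes E)\to H^2(G_S,V)\to\bigoplus_{v\in S}H^2(K_v,V).$$
The Poitou–Tate sequence has the same outer maps, with $(\mathrm{Sel}^*)^\vee$ in the middle. So $H^2(C\otimes E)$ and $\mathrm{Sel}^*$ have the same dimension $m$, and $\dim\mathrm{Sel}=m+r>0$.

We will use the following criterion. Consider a deformation whose fibre at $x$ and $t=0$ is identified with $C\otimes E$. Suppose that $h_{g_1},\dots,h_{g_s}$ span all bilinear forms, and that
$$\sum\beta_i(a_i)=0\ \Longrightarrow\ \sum h_{g_i}(a_i,\cdot)=0.\tag{4.3}$$
Then the deformation is versal. Indeed, the surjection $\sum h_{g_i}:\mathrm{Sel}^s\to(\mathrm{Sel}^*)^\vee$ factors through $\sum\beta_i:\mathrm{Sel}^s\to H^2(C\otimes E)$. Both targets have dimension $m$. So there is an isomorphism between them carrying each $\beta_i$ to $h_{g_i}$.

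Fix $j\ge1$ and $N\ge2j+m$. Put $B=R_{\mathfrak p}/\mathfrak p^jR_{\mathfrak p}$ and $D=B[t_1,\dots,t_s]/(t)^N$, where $s=m(m+r)$.

**Proposition 4.5.** *If $\operatorname{char}E=p$, there is a tame level $Q$ such that $x(\det u_Q)\ne0$, the map $R_Q\to D$ sending $t_i$ to $t_i$ is well defined, and $C_Q\otimes D$ is versal.*

*Proof.* Since $p^j=0$ in $B$, we can choose $k$ with $(1+t_i)^{p^k}=1$ in $D$. Take $\Omega=\Omega_k$, so that $\mathcal U$ is open in $G_S$. By Proposition 4.2, choose $g_1,\dots,g_s\in\mathcal U$ whose forms span. Spanning is an open condition. By Chebotarev's theorem we may therefore assume that $g_i=\mathrm{Fr}_{\mathfrak q_i}$ for a tame level $Q$.

Then $x(\det u_Q)\ne0$, so (3.1) identifies $C_Q\otimes E$ with $C\otimes E$. If $\sum\beta_i(a_i)=0$, then (2.1) gives a lift of $(a_i)$ with all $y_v\in\mathcal L_v$. Lemma 4.3 now gives (4.3). ∎

Now suppose $\operatorname{char}E=0$. Choose $g_1,\dots,g_s\in\mathcal U$ whose forms span, and tame levels $Q_k$ as in §4.2. Let $A$ represent $C$. By (3.1), we can represent $C_{Q_k}$ by a matrix $A_k$ with
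$$A_k(0)=\begin{pmatrix}A&*\\0&u_{Q_k}\end{pmatrix}$$
and with $\iota$ the inclusion. To arrange this, take a representative of the right size and lift a change of bases from $R$ to $R_{Q_k}$. Let $c_k\in\bigcap^rC_{Q_k}$ lift $\det(u_{Q_k})\iota(c)$.

Lift $A_k$ and $c_k$ to the compact ring $R[[t]]$, and pass to a subsequence converging to $A_\infty$ and $c_\infty$. Let $C_\infty$ be the complex defined by $A_\infty$. Since $(1+t_i)^{p^k}-1\to0$, we have $c_\infty\in\bigcap^rC_\infty$. Also
$$A_\infty(0)=\begin{pmatrix}A&*\\0&u_\infty\end{pmatrix},\qquad c_\infty(0)=\det(u_\infty)\iota(c),$$
where $u_\infty=\bigoplus(1-g_i)$ is invertible at $\mathfrak p$.

We check (4.3) for $C_\infty\otimes D$. Suppose $\sum\beta_i(a_i)=0$. After scaling, (2.1) gives an element $\xi\in\ker(A_\infty\otimes M_{\mathcal O_E})$ with $\epsilon_i$-components $a_i$.

For fixed $n$ and large $k$, the matrices $A_k$ and $A_\infty$ act identically on $M_{\mathcal O_E/p^n}$. So $\xi$ defines a class in $H^1(C_{Q_k}\otimes M_{\mathcal O_E/p^n})$. Its local classes $y_v$ come from $H^1(U_v\otimes\mathcal O_E/p^n)$. Choose $e$ so that $p^e$ kills the torsion in all the groups $H^2(U_v\otimes\mathcal O_E)$. Then $p^ey_v$ comes from $H^1(U_v\otimes\mathcal O_E)$, and Lemma 4.4 gives (4.3).

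In either characteristic we now have a versal complex over $D$ whose fibre at $t=0$ is $C\otimes B$. Its $\bigcap^r$ contains an element that specializes to a unit multiple of $c$. By Lemma 2.2(a), the image of $c$ lies in $Z(C\otimes B)$.

This holds for every $j$. Write $P$ for the source of a matrix $A$ representing $C$. Krull's intersection theorem, applied to $(\bigwedge^rP/Rz(A))_{\mathfrak p}$, gives $c\in Z(C)_{\mathfrak p}$. ∎

## 5. Proof of Theorem A

Return to the setting of §1.2. When we apply §3, we add the primes dividing $\mathfrak n$ to $S$, with the full local condition. We then add further primes, with the unramified condition, until the Picard group vanishes. Neither step changes the Selmer complex.

### 5.1. The basic Euler system

The complex $C_{\mathfrak n}$ has the local conditions $R\Gamma(K_v,T_v^+\otimes\Lambda_{\mathfrak n})$ for $v\mid p$, and $R\Gamma(G_v/I_v,T^{I_v}\otimes\Lambda_{\mathfrak n})$ for the other $v\in S$. It is perfect.

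The complex $C_{\mathfrak n}\otimes\mathbb F$ has cohomology only in degrees $0,\dots,3$. Its $H^0$ embeds in $\bar T^{G_K}=0$. By Poitou–Tate duality, its $H^3$ is a quotient of the dual of $(\bar T^*)^{G_K}=0$. So $C_{\mathfrak n}$ is two-term, and the Euler characteristic formulas show that its rank is $r$.

Every finite prime $v$ has infinite decomposition group in $\Gamma$. Hence $(N\otimes_R\Lambda_{\mathfrak n})^{G_v}=0$ for every finitely generated $R$-module $N$ with continuous $G_v$-action. (For finite $N$, use an open subgroup of $G_v$ acting trivially on $N$; then pass to the limit.) Applying this to $T/T_v^+$ for $v\mid p$, and to $H^1(I_v,T)$ for the other $v\in S$, gives $H^1(C_{\mathfrak n})=H_{\mathfrak n}$. The ring $\Lambda_{\mathfrak n}$ is reduced, so $\bigcap^rC_{\mathfrak n}=\bigcap^rH_{\mathfrak n}$.

Let $\mathfrak P=\mathfrak P_{\mathfrak n}$ be the kernel of $\Lambda_{\mathfrak n}\to\mathbb F[[\Gamma]]$. A splitting $\mathcal G_{\mathfrak n}=\Delta\times\Gamma$ gives
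$$\Lambda_{\mathfrak n}=R'[[X]],\qquad R'=R[[\Delta]],\qquad\mathfrak P=\mathfrak m_{R'}[[X]].$$
By Weierstrass preparation, $\Lambda_{\mathfrak n}$ injects into its localization at $\mathfrak P$.

For $\mathfrak q\nmid\mathfrak n$, the Euler factor $e_{\mathfrak q}=\det(1-\mathrm{Fr}_{\mathfrak q}\mid T_{\mathfrak n}(-1))$ is a unit at $\mathfrak P$. This is because the image of $\mathrm{Fr}_{\mathfrak q}$ in $\mathbb F[[\Gamma]]$ is transcendental over $\mathbb F$. As in (3.1), the map $\iota:C_{\mathfrak n}\to C_{\mathfrak{nq}}\otimes\Lambda_{\mathfrak n}$ has cone given by $1-\mathrm{Fr}_{\mathfrak q}$ on $T_{\mathfrak n}(-1)$. So $\iota$ is bijective on $H^1$, and $e_{\mathfrak q}\iota$ is injective on $\bigcap^r$. The Euler system relation says that $c_{\mathfrak{nq}}$ maps to $e_{\mathfrak q}\iota(c_{\mathfrak n})$.

By Lemma 2.1, the image of $Z(C_{\mathfrak{nq}})$ is $e_{\mathfrak q}\iota Z(C_{\mathfrak n})$. Dividing by $e_{\mathfrak q}\iota$ makes the cyclic modules $Z(C_{\mathfrak n})$ into an inverse system with surjective transition maps. Units lift along surjections of local rings, so we can choose compatible generators along a cofinal chain of $\mathfrak n$. This gives an Euler system $z$ with $Z(C_{\mathfrak n})=\Lambda_{\mathfrak n}z_{\mathfrak n}$ for all $\mathfrak n$.

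Now let $c$ be any Euler system. Each $c_{\mathfrak n}$ is liftable. Indeed, let $Q$ be a tame level, and let $\mathfrak d$ be the product of its primes. The required lift is the image of $c_{\mathfrak{nd}}$ under
$$\Lambda_{\mathfrak{nd}}\to(\Lambda_{\mathfrak n})_Q,\qquad\sigma\mapsto\sigma\prod(1+t_i)^{-\chi_i(\sigma)}.$$

### 5.2. The prime $\mathfrak P$

**Proposition 5.1.** *For every $\mathfrak n$, we have $c_{\mathfrak n}\in(\Lambda_{\mathfrak n})_{\mathfrak P}\,z_{\mathfrak n}$.*

*Proof.* Apply Theorem B at the point $\Lambda_{\mathfrak n}\to E=\operatorname{Frac}\mathbb F[[\Gamma]]$. Here $V=\bar T\otimes E(\gamma^{-1})$, where $\gamma:G_K\to\Gamma$ is the tautological character. This representation is absolutely irreducible.

For each finite $k$, the open subgroup fixing $\Omega_k$ and $\bar T$ contains an element $g$ with $\gamma(g)\ne1$. It acts by $\gamma(g)^{-1}$ on $V$ and by $\gamma(g)$ on $V^*$. This proves (B1) and (B3).

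Since $\gamma(G_v)$ is infinite, $H^0(K_v,N\otimes E(\gamma^{\pm1}))=0$ for every finite $\mathbb F[G_v]$-module $N$. By local duality, the groups $H^2$ vanish too. This gives (B2) for the Greenberg conditions and the full conditions. It also shows that the unramified conditions are acyclic. ∎

### 5.3. Removing the remaining poles

At a point of characteristic zero, each of (B1)–(B3) can fail. We restore them by twisting by a highly ramified character. We then return to the trivial character by a congruence.

Let $\mathcal O$ be the ring of integers of a finite extension of $\mathbb Q_p$, with uniformizer $\pi$. Put $\Lambda=\mathcal O[[\Gamma]]=\mathcal O[[X]]$. For a local homomorphism $y:R\to\mathcal O$, put $V_y=T\otimes_y\mathcal O[1/p]$. Call $y$ *good* if $T^{I_v}$ spans $V_y^{I_v}$ for all $v\in S$ with $v\nmid p$.

Given $y$ and a continuous character $\eta:\mathcal G_{\mathfrak n}\to\mathcal O^\times$, let $\lambda:\Lambda_{\mathfrak n}\to\Lambda$ extend $y$ by $\sigma\mapsto\eta(\sigma)\gamma(\sigma)$. Then $\lambda^{-1}(\pi\Lambda)=\mathfrak P$.

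For any coefficient ring $R_0$, an element of the localization of $R_0[[X]]$ at $\mathfrak m_{R_0}[[X]]$ has a Laurent expansion in $\varprojlim_n(R_0/\mathfrak m_{R_0}^n)((X))$. This expansion is functorial in $R_0$. An element of $\Lambda_{(\pi)}$ lies in $\Lambda$ exactly when its coefficients of negative degree vanish.

**Proposition 5.2.** *If $y$ is good and $\lambda(z_{\mathfrak n})\ne0$, then $\lambda(c_{\mathfrak n})\in\Lambda\,\lambda(z_{\mathfrak n})$.*

*Proof.* By the Euler system relations for $c$ and $z$, we may assume that $\eta$ is ramified at every prime dividing $\mathfrak n$. By Proposition 5.1, $\lambda(c_{\mathfrak n})=f\lambda(z_{\mathfrak n})$ for a unique $f\in\Lambda_{(\pi)}$. Define $\mu<\infty$ by
$$\operatorname{Fitt}H^2(C_{\mathfrak n}\otimes\Lambda_{(\pi)})=(\pi^\mu).$$

Fix $k$, and choose $\mathfrak q\nmid\mathfrak n$ and $\chi$ as in Lemma 3.1(b). Let $G=\langle\sigma_0\rangle$ be cyclic of order $p^k$. Let $c'$ and $z'$ be the images of $c_{\mathfrak{nq}}$ and $z_{\mathfrak{nq}}$ under
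$$\Lambda_{\mathfrak{nq}}\to\Lambda[G],\qquad\sigma\mapsto\eta(\sigma)\gamma(\sigma)\sigma_0^{\chi(\sigma)}.$$
Proposition 5.1 at level $\mathfrak{nq}$ gives $c'=f'z'$ with $f'\in\Lambda_{(\pi)}[G]$. By the Euler system relations, the augmentation of $f'$ is $f$.

*Claim.* There is an integer $i_0\ge0$, independent of $k$ and $\mathfrak q$, with the following property. If $\psi$ is a character of $G$ of order greater than $p^{i_0}$ and $\psi(z')\ne0$, then $\psi(f')\in\mathcal O_\psi[[\Gamma]]$. Here $\mathcal O_\psi$ is the ring of integers of the field generated over $\mathcal O[1/p]$ by the values of $\psi$.

The element $\psi(f')$ is already integral at the height one prime above $p$. So it suffices to check the hypotheses of Theorem B at every other height one prime of $\mathcal O_\psi[[\Gamma]]$. At such a prime,
$$V=V_y\otimes(\eta\nu\psi)^{-1}$$
for a character $\nu$ of $\Gamma$. This is absolutely irreducible because its reduction is.

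*Conditions (B1) and (B3).* Let $K'$ be the field cut out by $V_y\otimes(\eta\nu)^{-1}$ and $\mu_{p^\infty}$. It is unramified at $\mathfrak q$, so $\chi(G_{K'})=\mathbb Z/p^k$. The quotient of this group by $\chi(G_{K'\Omega_\infty})$ is an equivariant quotient of $\operatorname{Gal}(K'\Omega_\infty/K')$. So $G_K$ acts on it both trivially and by the cyclotomic character. It is therefore killed by $w=\#\mu_{p^\infty}(K)$.

Thus some $g\in G_{K'\Omega_\infty}$ has $\chi(g)=w$. If $\psi$ has order greater than $w$, then $g$ acts on $V$ by a $p$-power root of unity $\zeta\ne1$. It acts on $V^*$ by $\zeta^{-1}\ne\zeta$. This proves (B1) and (B3).

*Condition (B2) away from $p$.* At a prime dividing $\mathfrak{nq}$, inertia acts by a nontrivial character, so all local cohomology vanishes. At the other primes, $U_v\otimes E=R\Gamma(G_v/I_v,V^{I_v})$ because $y$ is good. This satisfies (B2) by inflation–restriction.

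*Condition (B2) above $p$.* The residue extension of $K_v(\mu_{p^\infty})/K_v$ is finite. So we can fix $\sigma_v\in G_v$ that acts trivially on $\mu_{p^\infty}$ and equals $\mathrm{Fr}_v^{d_v}$ modulo inertia, for some integer $d_v\ge1$. Its action on $V$ is $\psi(\sigma_0)^{-d_v}$ times its action on $V_y\otimes\eta^{-1}$.

If the order of $\psi$ exceeds a bound depending only on $y$ and $\eta$, then $\sigma_v$ has no eigenvalue $1$ on $V$ or on $V^*$. In that case $H^0$ and $H^2$ vanish for every $G_v$-subquotient of $V$, which gives (B2). The claim follows.

Next, there are at most $\mu$ values of $i\ge1$ for which some $\psi$ of order $p^i$ kills $z'$. To see this, write the coordinates of $z'$ as polynomials in $\sigma_0$ over $\Lambda$. For each such $i$, they are divisible by the minimal polynomial over $\mathcal O$ of a root of unity of order $p^i$. These minimal polynomials are monic, coprime over $\mathcal O[1/p]$, and take values in $\pi\mathcal O$ at $1$. On the other hand, the augmentations of the coordinates generate $\pi^\mu\Lambda_{(\pi)}$, because $e_{\mathfrak q}$ is a unit in $\Lambda_{(\pi)}$. This proves the bound.

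Let $a'\in\mathcal O[G]$ be a Laurent coefficient of $f'$ of negative degree. We have shown that, for at least $k-i_0-\mu$ values of $i\ge1$, every character of order $p^i$ kills $a'$. As a polynomial in $\sigma_0$, the element $a'$ is thus divisible by the product of the corresponding cyclotomic polynomials. Each of these has value $p$ at $1$.

So every Laurent coefficient of $f$ of negative degree is divisible by $p^{k-i_0-\mu}$. Since $k$ is arbitrary, $f\in\Lambda$. ∎

### 5.4. End of the proof

*Step 1: $c_{\mathfrak n}\in\Lambda_{\mathfrak n}z_{\mathfrak n}$.* Write $\Lambda_{\mathfrak n}=R'[[X]]$ as in §5.1. By Proposition 5.1, $c_{\mathfrak n}=fz_{\mathfrak n}$ with $f\in R'[[X]]_{\mathfrak P}$. Let $f^+\in R'[[X]]$ be the part of its Laurent expansion in nonnegative degrees.

Consider a local homomorphism $R'\to\mathcal O$ whose restriction to $R$ is good. It induces a map $\lambda$ as in §5.3. Either $\lambda(z_{\mathfrak n})=0$, or $\lambda(f)=\lambda(f^+)$ by Proposition 5.2. In both cases $\lambda(c_{\mathfrak n}-f^+z_{\mathfrak n})=0$.

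These homomorphisms separate the elements of $R'$. Indeed, $T^{I_v}$ is the kernel of a map $T\to T^n$ given by finitely many elements $\sigma-1$. As $R$ is reduced, there is a nonzerodivisor $\delta\in R$ such that the cokernels of these maps are projective over $R[1/\delta]$. Every $y$ with $y(\delta)\ne0$ is then good. The ring $R'$ embeds in $R'[1/p\delta]$, which is reduced and Jacobson, and whose residue fields at maximal ideals are finite over $\mathbb Q_p$. Hence $c_{\mathfrak n}=f^+z_{\mathfrak n}$.

*Step 2: $z$ generates $\mathrm{ES}(T)$.* The sets $\{f\in\Lambda_{\mathfrak n}:c_{\mathfrak n}=fz_{\mathfrak n}\}$ are nonempty and compact. They form an inverse system, because the maps $e_{\mathfrak q}\iota$ are injective. A point of the inverse limit is an element $f\in R[[\mathcal G]]$ with $c=fz$.

*Step 3: $z$ has zero annihilator.* Suppose $fz=0$. Apply Proposition 4.5 to $\Lambda_{\mathfrak n}$ at the point used in Proposition 5.1. The image of $f$ in $D$ kills $Z(C_Q\otimes D)$, since this module is generated by the image of some $z_{\mathfrak{nd}}$. By Lemma 2.2(b), $f$ vanishes in $(\Lambda_{\mathfrak n})_{\mathfrak P}/\mathfrak P^j$. This holds for every $j$, so $f$ vanishes in $\Lambda_{\mathfrak n}$. As $\mathfrak n$ is arbitrary, $f=0$. This proves Theorem A. ∎

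*Proof of the Corollary.* Write $c=fz$. Since $c_\Lambda\ne0$, some maximal minor of a matrix representing $C$ is nonzero. So $H^2(C)$ is torsion. The greatest common divisor $d$ of these minors generates $\operatorname{char}H^2(C)$, and $z_\Lambda/d$ is a basis of $\bigcap^rC$. Hence
$$\textstyle\bigcap^rC/\Lambda c_\Lambda\cong\Lambda/(df_\Lambda).$$
Finally, $f_\Lambda$ is a unit if and only if $f$ is, because $R[[\mathcal G]]$ is local. ∎

## 6. Proofs of the applications

### 6.1. Theorem D

All stable lattices are homothetic, so we may take $T$ to be Kato's lattice. Since $\bar T$ is odd and $p>2$, it is absolutely irreducible. We use two results of Kato.

* $\mathbf H^2(T)$ is torsion, and $\mathbf H^1(T)$ is free of rank one when $p$ is odd and $\bar T$ is irreducible [Ka, Theorem 12.4].
* $Z(f,T)$ has a submodule $Z$ of finite index that is generated by bottom classes of integral Euler systems for $T$ [Ka, Theorem 12.6 and Example 13.3].

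Decompose the Iwasawa algebra using the powers of the Teichmüller character. For each corresponding twist of $T$, take the full local condition at $p$, so that $r=1$. The groups $H^i(C)$ of the Corollary are then the components of $\mathbf H^i(T)$. In particular, both versions of $H^2$ are the kernel of localization of Iwasawa $H^2$ at the primes of $S$ other than $p$.

The Corollary gives $Z\subset\operatorname{char}(\mathbf H^2(T))\cdot\mathbf H^1(T)$. The right side is free of rank one, so the quotient of $\mathbf H^1(T)\otimes\mathbb Q$ by it has no nonzero finite submodule. It therefore contains $Z(f,T)$. This proves (a).

For (b), Kato's Coleman map and Poitou–Tate sequence [Ka, §17.13] turn (a) into
$$L_p(\mathcal E')\in\operatorname{char}X(\mathcal E')\tag{6.1}$$
for every elliptic curve $\mathcal E'/\mathbb Q$ that is good ordinary at $p$ and has $\mathcal E'[p]$ irreducible.

Burungale, Castella and Skinner prove an integral converse for a product, assuming only that $p\ge5$ is good ordinary and $\mathcal E[p]$ is irreducible [BCS, §1.5 and the proof of Theorem 1.1.2]. For a suitable biquadratic field unramified at $p$, it states that
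$$\prod\operatorname{char}X(\mathcal E')\subset\Big(\prod L_p(\mathcal E')\Big),$$
where $\mathcal E'$ runs over the twists of $\mathcal E$ by the four characters of that field. Together with (6.1), this forces equality for each factor. ∎

### 6.2. Theorem E

We first check the hypotheses of Theorem C on $V$. The Zariski closure of the image of $\rho_1\times\rho_2$ is reductive. Let $\mathbf D\subset\mathrm{SL}_2\times\mathrm{SL}_2$ be the derived group of its identity component. Since $f_1$ is not CM, $\mathbf D$ surjects onto the first factor [Ri, §4].

The group $\mathbf D$ is not the graph of an isomorphism. Otherwise $\operatorname{ad}^0\rho_1$ and $\operatorname{ad}^0\rho_2$ would agree on an open subgroup, although their Hodge–Tate weights differ. So $\mathbf D\supset\mathrm{SL}_2\times1$. As $\rho_2$ is absolutely irreducible, so is $V$.

The extension $\Omega_\infty/\mathbb Q$ is solvable and $\mathrm{SL}_2$ is perfect. Hence the Zariski closure of the image of $G_{\Omega_\infty}$ also contains $\mathrm{SL}_2\times1$, and in particular contains $(-1,1)$. So $\det(1-g\mid V)$ does not vanish identically on $G_{\Omega_\infty}$. This is (B3).

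A symmetric equivariant pairing $V\times V\to E(1)$ is invariant under $\mathrm{SL}_2\times1$. It is therefore a multiple of the product of the alternating forms on $\rho_1$ and $\rho_2$. Complex conjugation preserves that product and acts by $-1$ on $E(1)$. So the pairing is zero.

Next we describe $V$ at $p$. Ordinarity gives $G_p$-stable subspaces $V'\subset V^+\subset V$ of dimensions $2$ and $3$. Here $V'$ comes from the ordinary line of $\rho_1$, and $V/V^+$ comes from the product of the two unramified quotients. Give the cyclotomic character Hodge–Tate weight $1$. Then $V'$ has weights $k_1-n$ and $k_1+k_2-1-n$, which are positive. The quotient $V/V'$ has weights $1-n$ and $k_2-n$, which are at most $0$.

The crystalline Frobenius of $V$ is pure of weight $2n-k_1-k_2$. A trivial constituent of $V|_{G_p}$ would force $n=k_2$ and $2n=k_1+k_2$. A cyclotomic constituent would force $n=k_1-1$ and $2n=k_1+k_2-2$. Both contradict $k_1>k_2$. Hence
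$$H^1_f(\mathbb Q_p,V)=H^1(\mathbb Q_p,V')\subset H^1(\mathbb Q_p,V^+)\subset H^1(\mathbb Q_p,V),$$
and these spaces have dimensions $2$, $3$ and $4$.

We use two results of Kings, Loeffler and Zerbes, neither of which involves Hyp(BI). Let $d>1$ be prime to $6pN_1N_2$, and include the primes dividing $d$ in $S$.

* The Beilinson–Flach classes with auxiliary integer $d$ give an Euler system over the cyclotomic tower for a lattice in $V$. It satisfies the condition $V^+$ at $p$ [KLZ, Proposition 8.1.7 and Theorem 11.4.1].
* Its bottom class $c\in H^1(\mathbb Q,V)$ has nonzero image in $H^1(\mathbb Q_p,V^+/V')$ if
$$\big(d^2-d^{2n+2-k_1-k_2}(\varepsilon_1\varepsilon_2)(d)^{-1}\big)\,L(f_1,f_2,n)\ne0.$$
This is their explicit reciprocity law [KLZ, Theorem B], combined with Hida's interpolation formula. The Euler factor at $p$ in that formula is nonzero because $V|_{G_p}$ has no trivial or cyclotomic constituent.

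Our hypotheses allow us to choose $d$ so that this quantity is nonzero. Put $\mathcal L_p=H^1(\mathbb Q_p,V^+)$, and let $\mathcal L_v$ be the unramified subspace for $v\ne p$. Classes coming from the cyclotomic tower are unramified at the primes $v\ne p$ of $S$, by §5.1. So Theorem C applies and gives $\mathrm{Sel}^*=0$.

Let $b\in H^1_f(\mathbb Q,V^*)$. By global reciprocity, $b$ is orthogonal to $c$ at $p$. Since
$$\mathcal L_p=H^1_f(\mathbb Q_p,V)\oplus E\operatorname{loc}_p(c),$$
we get $b\in\mathrm{Sel}^*=0$. Finally, the Greenberg–Wiles formula gives
$$\dim H^1_f(\mathbb Q,V)-\dim H^1_f(\mathbb Q,V^*)=\dim H^1_f(\mathbb Q_p,V)-\dim V^{G_{\mathbb R}}=2-2=0.$$
This proves Theorem E. ∎

If $\bar\rho_1\otimes\bar\rho_2$ is absolutely irreducible, Theorem A and its Corollary also apply to this Euler system, with $r=3-2=1$. They give the integral divisibility in the Beilinson–Flach main conjecture without the rest of Hyp(BI).
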